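\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dsp}{\displaystyle}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title[Instability of large Green-Naghdi solitary waves]{Instability of large solitary waves for the 1D Green-Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a flat bottom, the $1D$ Green-Naghdi equations have an explicit solitary wave of every speed $c>1$. The small ones are known to be linearly stable, and numerical experiments have suggested that all of them are stable. We prove that every solitary wave of sufficiently large speed is linearly and nonlinearly unstable. The instability is oscillatory. We exhibit unstable eigenvalues with real parts of order $c^{-3}\log c$, whose number tends to infinity with $c$.
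\end{abstract}

\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
When gravity waves are much longer than the depth of the fluid, the free surface Euler equations can be approximated by a system posed in the horizontal variable alone. If no restriction is put on the amplitude and the first dispersive correction is kept, this system is the one derived by Serre \cite{Serre}, Su and Gardner \cite{SG} and Green and Naghdi \cite{GN}. It was justified as an asymptotic model in \cite{Li06,AL}. Let $\varepsilon$ be the ratio of the amplitude to the depth, and $\mu$ the square of the ratio of the depth to the wavelength. In one dimension and over a flat bottom, the surface elevation $\zeta$ and the averaged velocity $u$ solve
\begin{equation}\label{GN}
\left\{
\begin{array}{l}
\dsp\partial_t\zeta+\partial_x(hu)=0,\qquad h=1+\varepsilon\zeta,\vspace{1mm}\\
\dsp h(\partial_tu+\varepsilon uu_x+\zeta_x)=\frac{\mu}{3}\partial_x\big(h^3(u_{xt}+\varepsilon uu_{xx}-\varepsilon u_x^2)\big).
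\end{array}
\right.
\end{equation}
The Cauchy problem is well understood on times of order $1/\varepsilon$. Li \cite{Li06} and, for general bottoms, Israwi \cite{Israwi} proved that data in $H^s\times H^{s+1}$, $s>3/2$, with depth bounded from below, give rise to a unique solution in the same space on this time scale.

On longer times, the first objects to understand are the solitary waves. Taking $(t,x)/\sqrt\mu$ and $\varepsilon(\zeta,u)$ as new variables, we may assume that $\varepsilon=\mu=1$, and we do so from now on. For every $c>1$, the system (\ref{GN}) then has the solution $U_c(x-ct)$, where $U_c=(\zeta_c,u_c)$ is given by
\begin{equation}\label{sol}
\zeta_c(z)=(c^2-1)\sech^2(\kappa z),\qquad u_c=\frac{c\,\zeta_c}{1+\zeta_c},\qquad \kappa=\frac{\sqrt{3(c^2-1)}}{2c}.
\end{equation}
Whether all these waves are stable has remained an open question. The variational theory of \cite{GSS} does not apply, because the relevant second variation has infinitely many directions of each sign \cite{Li02}. Li \cite{Li01} proved linear stability for $c$ close to $1$, by comparison with the KdV equation; the analogous result for the Euler equations is due to Pego and Sun \cite{PS}. Large solitary waves of the Euler equations are unstable beyond the first maximum of the energy along the branch (Tanaka \cite{Tanaka}, Lin \cite{Lin}). This mechanism is absent from (\ref{GN}), since the energy of $U_c$ is strictly increasing in $c$. Numerically, instabilities have been reported for steep periodic waves \cite{CC}, but the experiments of Duch\^ene and Klein \cite{DK} on solitary waves, which include large speeds, point to stability.

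The purpose of this paper is to answer the question in the negative. We prove that for each $j\ge1$ and all $c$ large enough, the equations linearized at $U_c$ have an eigenvalue $\lambda_j(c)$ with
$$
\operatorname{Im}\lambda_j(c)\sim\frac{\sqrt3}{2}\,\frac{\tau_j}{c},\qquad
\re\lambda_j(c)\sim\frac{\sqrt3}{2}\,\frac{\tau_j^2}{\tau_j^2+2}\,\frac{\log c}{c^3}\qquad(c\to\infty),
$$
where $\tau_j$ is the $j$-th positive root of $\tan\tau=-\tau$. We deduce that $U_c$ is orbitally unstable for the nonlinear equations: there are perturbations, arbitrarily small in any Sobolev norm, that move a fixed $L^2$ distance away from the whole family (\ref{sol}).

The proof uses mass Lagrangian coordinates, which are classical for these equations (see for instance \cite{DKM,GNST}), and an Evans function in the spirit of Pego and Weinstein \cite{PW}. The closest phenomenon we know of is the oscillatory instability found by Pego, Smereka and Weinstein \cite{PSW}, with the help of numerical computations, for a system of coupled Boussinesq equations. Our argument involves no numerical computation. It rests on an exact reduction of the eigenvalue problem which makes the singular limit $c\to\infty$ tractable. In this limit the zeros that we follow become purely imaginary, and a logarithmic correction moves them to the right.

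\subsection{Organization of the paper}
Section \ref{pr} reduces the eigenvalue problem to a condition at the crest of the wave. This condition is analyzed for large $c$ in Section \ref{la}. The main theorem is stated and proved in Section \ref{mr}. Appendix \ref{appA} contains the construction of the solution of the linear problem that decays ahead of the wave, and Appendix \ref{appB} the growth estimate for the linearized flow.

\subsection{Notation}
We write $f\lesssim g$, or $f=O(g)$, if $|f|\le Cg$ for some constant $C$. In Lemma \ref{front}, Propositions \ref{expansion} and \ref{eigen} and Appendix \ref{appA}, these constants are \emph{independent of $c$}; elsewhere $c$ is fixed and they may depend on it.

The norm of $L^2=L^2(\R)$ is $|\cdot|_2$, and $H^s=H^s(\R)$ is the usual Sobolev space. As in \cite{Israwi}, we set $X^s=H^s\times H^{s+1}$. The spaces are complexified whenever spectral questions are discussed. We use the Fourier multiplier $\Lambda=(1-\frac13\partial_x^2)^{1/2}$, and the same letter when the variable has another name.

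\section{Instability of the solitary waves in $1D$}

The second equation of (\ref{GN}) can be written
$$
h(\partial_t+u\partial_x)u+\partial_xp=0,\qquad p=\frac{h^2}{2}+\frac{h^2}{3}(\partial_t+u\partial_x)^2h .
$$
We label the fluid columns by the mass $m$. Their positions $\Phi(t,m)$ satisfy $\partial_m\Phi=v:=1/h$ and $\partial_t\Phi=u$. Keeping the same letters for the unknowns in the variables $(t,m)$, we obtain the equivalent system
\begin{equation}\label{lag}
v_t=u_m,\qquad u_t+p_m=0,\qquad h_{tt}=\frac{3p}{h^2}-\frac32 .
\end{equation}
The first two equations give $v_{tt}=-p_{mm}$, so that the third one can be replaced by
\begin{equation}\label{ell}
-p_{mm}+3v^4p=\frac32v^2+\frac{2u_m^2}{v}.
\end{equation}

\begin{remark}
The two forms of the last equation play different roles. The form (\ref{lag}) is used to locate the eigenvalues. The form (\ref{ell}) shows that the problem is semilinear in these coordinates, and is used for the nonlinear instability.
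\end{remark}

\subsection{Preliminary results}\label{pr}

\begin{lemma}\label{ode}
Let $k\ge1$ be an integer. If $V=(v-1,u)\in X^k$ and $\inf v>0$, then (\ref{ell}) has a unique solution $p\in\frac12+H^{k+2}$. The map $F(V)=(u_m,-p_m)$ is smooth from this open subset of $X^k$ to $X^k$, and commutes with translations.
\end{lemma}
\begin{proof}
The equation for $q=p-\frac12$ is $(-\partial_m^2+3v^4)q=\frac32(v^2-v^4)+2u_m^2/v$. Since $H^k$ is an algebra, the right-hand side is a smooth function of $V$ with values in $H^k$. By the Lax-Milgram lemma and elliptic regularity, the operator on the left is an isomorphism from $H^{k+2}$ to $H^k$. It depends smoothly on $v$, hence so does its inverse.
\end{proof}

Thus (\ref{lag}) is the differential equation $\partial_tV=F(V)$ in $X^k$. To describe the solitary wave in these coordinates, define $z(\xi)$ by $\xi=\int_0^z(1+\zeta_c)$. The corresponding flow is $\ul\Phi(t,m)=ct+z(m-ct)$, and the other unknowns $\ul h,\ul v,\ul u,\ul p$ and $\ul V=(\ul v-1,\ul u)$ are functions of $\xi=m-ct$. In the variables $(t,\xi)$, the linearization of $\partial_tV=F(V)$ at $\ul V$ has the generator
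$$
A=c\,\partial_\xi+F'(\ul V).
$$

We introduce the parameters and variables
$$
\delta=\frac1{c^2-1},\qquad\gamma=c\kappa\delta=\frac{\sqrt{3\delta}}{2},\qquad\sigma=-\frac{\gamma\xi}{c},\qquad r=1-\tanh(\kappa z)\in(0,2).
$$
The region ahead of the wave is $\sigma\to-\infty$, where $r\to0$ exponentially fast in $\sigma$. The crest is at $\sigma=0$, $r=1$. We also set
$$
\theta=1-r,\qquad G=1-\theta^2,\qquad K=G+\delta,\qquad\rho=\frac GK=1-\frac{\delta}{K},\qquad\beta=\frac{2\delta}{K^2}.
$$
Then $\ul h=K/\delta$, $\ul u=c\rho$ and $\ul p=\frac12+c^2\rho$. Until the end of Section \ref{la} and in Appendix \ref{appA}, $\partial$ stands for $d/d\sigma$ and a prime for $d/dr$. One has
\begin{equation}\label{rules}
\partial f=\rho f',\qquad K'=2\theta,\qquad\rho'=\beta\theta,\qquad\theta^2=1+\delta-K .
\end{equation}

Let $y,\eta,\pi$ be the first variations of $\Phi,h,p$. By (\ref{lag}), they satisfy
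\begin{equation}\label{lin}
\eta=-\ul h^2y_m,\qquad y_{tt}+\pi_m=0,\qquad\eta_{tt}+\frac{6\ul p}{\ul h^3}\eta=\frac{3\pi}{\ul h^2}.
\end{equation}
We look for solutions
$$
(y,\eta,\pi)=e^{\lambda t}\big(Y,\,2\kappa N,\,c\gamma\Pi\big)(\sigma),\qquad\lambda=\gamma a,\quad a\in\C .
$$
On such functions $\partial_t$ acts as $\gamma(a+\partial)$ and $\partial_m$ as $-(\gamma/c)\partial$. Since $c^2\delta=1+\delta$, the system (\ref{lin}) becomes
\begin{equation}\label{sys2}
\partial Y=\beta N,\qquad\partial\Pi=(a+\partial)^2Y,\qquad(a+\partial)^2N+\Omega N=(1+\delta)\beta\Pi,
\end{equation}
with $\Omega=4\delta\big(2(1+\delta)\rho+\delta\big)/K^3$. In terms of
$$
P=(a+\partial)Y-\Pi,\qquad M=\frac{(a+\partial)N}{1+\delta},
$$
this is the following first order system for $W=(Y,P,N,M)$:
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
\partial Y=\beta N,\\
\partial P=-a^2Y-a\beta N,\\
\partial N=(1+\delta)M-aN,\\
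\partial M=-aM+\beta(aY-P)+\big(\beta^2-\frac{\Omega}{1+\delta}\big)N.
\end{array}
\right.
\end{equation}

\begin{definition}
A number $\lambda$ with $\re\lambda>0$ is an unstable eigenvalue of $U_c$ if the linearization of (\ref{GN}) at $U_c(x-ct)$ has a solution $e^{\lambda t}\Psi(x-ct)$, where $\Psi\ne0$ is smooth and decays exponentially together with all its derivatives.
\end{definition}

The next lemma shows that it is enough to solve (\ref{sys}) in the front half of the wave.

\begin{lemma}\label{crest}
Let $\re a>0$, and let $W$ be a nonzero solution of (\ref{sys}) which decays exponentially as $\sigma\to-\infty$. If
\begin{equation}\label{cond}
NM-YP=0\quad\hbox{at }\sigma=0,
\end{equation}
then $\lambda=\gamma a$ is an unstable eigenvalue of $U_c$, and an eigenvalue of $A$ in every $X^k$.
\end{lemma}
\begin{proof}
\textbf{Step 1}. We count the solutions that decay as $\sigma\to+\infty$. The coefficients $\beta$ and $\Omega$ converge exponentially to $2/\delta$ and $4/\delta$. The characteristic polynomial of the limit system is
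$$
\nu^2\Big((\nu+a)^2+\frac4\delta\Big)-\frac{4(1+\delta)}{\delta^2}(\nu+a)^2 .
$$
If a root $\nu$ is purely imaginary, then $(\nu+a)^2$ is real and nonpositive, which forces $\re a=0$. The number of roots with negative real part is therefore constant in the half plane $\re a>0$. As $a\to+\infty$, two roots tend to $\pm2\sqrt{1+\delta}/\delta$ and the other two are $-a+O(1)$, so this number is three. By the roughness of exponential dichotomies \cite{Coppel}, the solutions of (\ref{sys}) that decay exponentially at $+\infty$ form a space $E$ of dimension three.

\textbf{Step 2}. We prove that $W\in E$. If $W_1$ solves (\ref{sys}) and $W_2$ solves the same system with $-a$ in place of $a$, a direct differentiation shows that
$$
\langle W_1,W_2\rangle=Y_1P_2-P_1Y_2+N_1M_2-M_1N_2
$$
does not depend on $\sigma$. Since $\beta$ and $\Omega$ are even in $\sigma$, the function
$$
\widetilde W(\sigma)=(-Y,P,N,-M)(-\sigma)
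$$
solves the system with $-a$. It is nonzero and decays at $+\infty$. Hence $\langle\cdot,\widetilde W\rangle$ is a nonzero linear form on the four-dimensional space of solutions of (\ref{sys}), and it vanishes on $E$. Its kernel is therefore exactly $E$. Evaluating at $\sigma=0$ gives $\langle W,\widetilde W\rangle=2(YP-NM)=0$, so that $W\in E$.

\textbf{Step 3}. By Step 2 and the equations, $W$ and all its derivatives decay exponentially at both ends. Moreover $Y\not\equiv0$, since otherwise (\ref{sys}) would give successively $N=0$, $M=0$ and $P=0$. We have thus a solution $(y,\eta,\pi)$ of (\ref{lin}), and $\pi$ is the unique decaying solution of the linearization of (\ref{ell}). It follows that $e^{-\lambda t}(y_m,y_t)$ is an eigenvector of $A$.

To return to the Eulerian variables, let $y_1$ be the real or the imaginary part of $y$. For small $\alpha$ and bounded times, the flow $\ul\Phi+\alpha y_1$ defines a depth and a velocity which satisfy the first equation of (\ref{GN}) exactly and the second one up to $O(\alpha^2)$. Differentiating at $\alpha=0$, we find that
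$$
\big(-\partial_x(\ul hy),\;y_t-y\,\partial_x\ul u\big),
$$
where $y_t$ is taken at fixed $m$ and everything is then expressed in terms of $(t,x)$, solves the linearization of (\ref{GN}). It has the form $e^{\lambda t}\Psi(x-ct)$. Its first component is not zero, because $\ul hy$ is a nonzero decaying function.
\end{proof}

For large $c$, the coefficients of (\ref{sys}) are large in a layer $r\lesssim\delta$ at the foot of the wave. The following change of unknowns removes the main effect of this layer. It is based on the solution $(Y,N)=(\rho,\rho\theta)$, for $a=0$, which comes from the translation invariance. For a function $\varphi$ on $(0,1]$, we write
\begin{equation}\label{deff}
Z(r)=\int_0^r\varphi,\qquad f[\varphi]=\Big(2a\Big(1-\frac{\delta^2}{K^2}\Big)-a^2\rho\theta\Big)\varphi+a^2(1+\delta)\beta Z .
\end{equation}

\begin{lemma}\label{reduction}
Let $\varphi$ and $n$ be smooth on $(0,1]$, with $\varphi$ integrable, and assume that
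\begin{equation}\label{red}
\left\{
\begin{array}{l}
\dsp(\rho^2n')'+2a(\rho n)'+(a^2+2\beta\rho)n=f[\varphi],\vspace{1mm}\\
\dsp\varphi'=2\delta n/G^2 .
\end{array}
\right.
\end{equation}
Then a solution of (\ref{sys}) for $\sigma\le0$ is given by
\begin{equation}\label{subst}
Y=\rho\varphi,\qquad P=-aY-a^2Z,\qquad N=\rho\theta\varphi+n,\qquad M=\frac{(a+\partial)N}{1+\delta},
\end{equation}
and one has
\begin{equation}\label{dN}
\partial N=\rho(\beta\theta^2-\rho)\varphi+(\rho n)' .
\end{equation}
\end{lemma}
\begin{proof}
The second equation of (\ref{red}) reads $\rho^2\varphi'=\beta n$. With (\ref{rules}), it gives $\partial Y=\beta N$. Since $\partial Z=Y$, the function $\Pi=\partial Y+2aY+a^2Z$ satisfies $\partial\Pi=(a+\partial)^2Y$ and $P=(a+\partial)Y-\Pi$. It remains to check the last equation of (\ref{sys2}). With $L=\partial^2+\Omega-(1+\delta)\beta^2$, this equation is
\begin{equation}\label{LN}
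LN=-2a\,\partial N-a^2N+(1+\delta)\beta(2aY+a^2Z).
\end{equation}
Let $N_*=\rho\theta$. From (\ref{rules}) we get
\begin{equation}\label{Nstar}
\partial N_*=\rho(\beta\theta^2-\rho)=(1+\delta)\beta\rho-1+\frac{\delta^2}{K^2}.
\end{equation}
Applying $\partial$ to the last expression gives $LN_*=0$. Next,
$$
\partial N=(\partial N_*)\varphi+\theta\rho^2\varphi'+\rho n'=(\partial N_*)\varphi+\beta\theta n+\rho n',
$$
which is (\ref{dN}). Consequently $N_*\partial N-N\partial N_*=\rho^2(\theta n'+n)$. We apply $\partial$ to this identity and divide by $N_*$, which is positive for $r<1$, to obtain
$$
LN=(\rho^2n')'+2\beta\rho n .
$$
On the other hand, by (\ref{dN}) and (\ref{Nstar}), the right-hand side of (\ref{LN}) is equal to $f[\varphi]-2a(\rho n)'-a^2n$. So (\ref{LN}) is the first equation of (\ref{red}).
\end{proof}

\subsection{Linear analysis}\label{la}
We now let $\delta\to0$, with $a$ in a fixed disc, and we set $\ell=\log(1/\delta)$. For $0<r\le1$ and $\delta\le1$, we shall often use that
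\begin{equation}\label{elem}
r\le G=\rho K\le2r,\qquad r+\delta\le K\le3,\qquad\frac r3\le\rho\le1 .
\end{equation}
The solution that decays ahead of the wave is provided by the following lemma, which is proved in Appendix \ref{appA}.

\begin{lemma}\label{front}
Let $a_0>0$. For $\delta$ small enough and $|a|<a_0$, the system (\ref{red}) has a smooth solution on $(0,1]$ such that $\varphi(1)=1$ and
\begin{equation}\label{bounds}
|n|\lesssim K^2\rho^{1/2},\qquad|n'|\lesssim K\rho^{-1/2},\qquad|\varphi-1|\lesssim\delta\rho^{-1/2},
\end{equation}
with constants that depend only on $a_0$. The values $n(1)$, $n'(1)$ and $Z(1)$ are holomorphic functions of $a$.
\end{lemma}

Let $W$ be the corresponding solution (\ref{subst}), extended to all $\sigma\in\R$ by (\ref{sys}). It is not zero, since $Y=1/(1+\delta)$ at the crest. For fixed $\delta$, the formulas (\ref{subst}), (\ref{dN}) and (\ref{bounds}) show that $W=O(r^{1/2})$ as $r\to0$. Hence $W$ decays exponentially as $\sigma\to-\infty$. We define the holomorphic function
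$$
D_\delta(a)=(1+\delta)(NM-YP)\big|_{\sigma=0}.
$$
By Lemma \ref{crest}, each zero of $D_\delta$ with positive real part yields an unstable eigenvalue.

\begin{proposition}\label{expansion}
As $\delta\to0$, uniformly for $|a|<a_0$,
$$
D_\delta(a)=a\Big(d(a)+\delta\ell\,a(2a-1)e^{-2a}\Big)+O(\delta),\qquad d(a)=1+a+(a-1)e^{-2a}.
$$
\end{proposition}
\begin{proof}
By (\ref{bounds}), $\rho^2n'$ and $\rho n$ vanish at $r=0$. Integrating the first equation of (\ref{red}), we get
\begin{equation}\label{integ}
\rho^2n'+2a\rho n+\int_0^r(a^2+2\beta\rho)n=\int_0^rf[\varphi].
\end{equation}
$\bullet$ Estimate of the left-hand side. Since $1-\rho=\delta/K$, we have from (\ref{elem}) and (\ref{bounds})
$$
(1-\rho^2)|n'|\lesssim\delta r^{-1/2},\qquad(1-\rho)|n|\lesssim\delta,\qquad\beta\rho|n|\lesssim\delta .
$$
The left-hand side of (\ref{integ}) is therefore $n'+2an+a^2\int_0^rn+O(\delta r^{-1/2})$.\\
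$\bullet$ Estimate of the right-hand side. The last bound of (\ref{bounds}) gives $f[\varphi-1]=O(\delta)$; see (\ref{estf}) below. Moreover
$$
f[1]=2a-a^2\theta-\frac{2a\delta^2}{K^2}+a^2\delta\Big(\frac\theta K+(1+\delta)\frac{2r}{K^2}\Big).
$$
Since $2r=K-\delta+r^2$, $1=\theta+r$ and $r\le K$, we have $2r/K^2=\theta/K+O(1+\delta/K^2)$. It follows that
$$
f[\varphi]=2a-a^2\theta+a^2\delta\,\frac{2\theta}{K}+O\Big(\delta+\frac{\delta^2}{K^2}\Big).
$$
The integral of the error term over $(0,1)$ is $O(\delta)$. As $K'=2\theta$ and $K(0)=\delta$,
$$
\int_0^r\frac{2\theta}{K}=\ell+\log K=\ell+O(r^{-1/2}).
$$
$\bullet$ Expansion of $n$. We have shown that
\begin{equation}\label{approx}
n'+2an+a^2\int_0^rn=\int_0^r(2a-a^2\theta)+a^2\delta\ell+O(\delta r^{-1/2}),\qquad n(0)=0 .
\end{equation}
Without the error term, the solution of this problem is
$$
n_{\rm app}(r)=\big(1+(a-1+a^2\delta\ell)r\big)e^{-ar}-\theta .
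$$
Indeed, $(a+d/dr)^2n_{\rm app}=2a-a^2\theta$, $n_{\rm app}(0)=0$ and $n_{\rm app}'(0)=a^2\delta\ell$. Since $r^{-1/2}$ is integrable, Gronwall's lemma gives $n-n_{\rm app}=O(\delta)$ on $[0,1]$. Then (\ref{approx}) gives $(n-n_{\rm app})'(1)=O(\delta)$. Thus, at $r=1$,
$$
n=a(1+a\delta\ell)e^{-a}+O(\delta),\qquad an+n'-1=(a-1+a^2\delta\ell)e^{-a}+O(\delta).
$$
$\bullet$ Evaluation at the crest. At $r=1$ we have $\theta=0$, $\rho'=0$, $\rho=1+O(\delta)$, $\varphi=1$ and $Z=1+O(\delta)$. By (\ref{subst}) and (\ref{dN}), up to errors $O(\delta)$,
$$
Y=1,\qquad P=-a-a^2,\qquad N=n,\qquad M=an+n'-1 .
$$
Therefore
$$
D_\delta(a)=a(1+a)+a(1+a\delta\ell)(a-1+a^2\delta\ell)e^{-2a}+O(\delta),
$$
and the result follows because $\delta^2\ell^2\lesssim\delta$.
\end{proof}

For $j\ge1$, let $\tau_j>0$ be the solution of $\tau+\arctan\tau=j\pi$. These numbers are the positive roots of $\tan\tau=-\tau$, and $\tau_1\approx2.03$.

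\begin{proposition}\label{eigen}
Let $j\ge1$. For $\delta$ small enough, $D_\delta$ has a zero
$$
a=i\tau_j+b_j\,\delta\ell+O(\delta),\qquad b_j=\frac{\tau_j^2+i\tau_j(2\tau_j^2+1)}{2(\tau_j^2+2)},
$$
where the constant depends only on $j$. In particular, $\re a>0$ for $\delta$ small enough.
\end{proposition}
\begin{proof}
We take $a_0=\tau_j+1$. At $a=i\tau_j$ one has $e^{-2a}=(1+a)/(1-a)$. Hence $d(a)=0$, and
$$
\frac{\partial d}{\partial a}=1+(3-2a)e^{-2a}=\frac{4-2a^2}{1-a}=:d_j\ne0 .
$$
At the same point,
$$
-\frac{a(2a-1)e^{-2a}}{d_j}=-\frac{a(2a-1)(1+a)}{4-2a^2}=b_j .
$$
Let $a_j=i\tau_j+b_j\delta\ell$. By Proposition \ref{expansion} and Taylor's formula, there is a constant $C_j$ such that
$$
\Big|\frac{D_\delta(a)}{a}-d_j(a-a_j)\Big|\le C_j\delta\qquad\hbox{for }|a-a_j|\le\delta\ell .
$$
For small $\delta$, this disc contains the circle of center $a_j$ and radius $2C_j\delta/|d_j|$. By Rouch\'e's theorem, $D_\delta$ has a zero inside this circle. The last assertion holds because $\re b_j>0$ and $\ell\to\infty$.
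\end{proof}

To pass to the nonlinear equations, we need to know that the growth of the linearized flow is governed by an eigenvalue. The following result is proved in Appendix \ref{appB}.

\begin{proposition}\label{growth}
Let $c>1$, and assume that $A$ has an eigenvalue with positive real part. Then $A$ has an eigenvalue $\lambda_*$ of maximal real part $\omega>0$. Its eigenvectors belong to every $X^k$, and for each integer $k\ge1$,
$$
\|e^{tA}\|_{X^k\to X^k}\le C_k\,e^{3\omega t/2},\qquad t\ge0 .
$$
\end{proposition}

\subsection{Main result}\label{mr}
We can now state and prove the instability of the large solitary waves.

\begin{theorem}\label{th1}
(i) For every $j\ge1$ there exists $c_j>1$ such that, for all $c\ge c_j$, the solitary wave $U_c$ has an unstable eigenvalue $\lambda_j(c)$ satisfying, as $c\to\infty$,
$$
\lambda_j(c)=\frac{\sqrt3}{2c}\Big(i\tau_j+\frac{\tau_j^2+i\tau_j(2\tau_j^2+1)}{\tau_j^2+2}\,\frac{\log c}{c^2}+O\Big(\frac1{c^2}\Big)\Big).
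$$
In particular, the number of unstable eigenvalues tends to infinity with $c$.\\
(ii) Let $c\ge c_1$. There exist $\omega\ge\re\lambda_1(c)$ and a smooth solution $U=(\zeta,u)$ of (\ref{GN}) on $(-\infty,0]\times\R$, with depth bounded from below by a positive constant, such that for every $s\ge0$,
\begin{equation}\label{conv}
|U(t)-U_c(\cdot-ct)|_{X^s}\le C_s\,e^{\omega t},\qquad t\le0,
\end{equation}
and
\begin{equation}\label{dist}
\eta_0:=\inf_{c'>1,\;x_0\in\R}|U(0)-U_{c'}(\cdot-x_0)|_2>0 .
\end{equation}
Consequently, $U_c$ is orbitally unstable. For every $s>3/2$, each neighborhood of $U_c$ in $X^s$ contains an initial condition whose solution stays smooth until it reaches an $L^2$ distance $\eta_0$ from the set of all the waves (\ref{sol}) and their translates.
\end{theorem}

\begin{remark}
The function $d$ has a simple formal interpretation. For large $c$, the wave behaves like a fountain. Fluid is thrown upwards at the front, falls freely during the time $T\approx4c/\sqrt3$, and pushes the wave forward when it lands at the back. A perturbation $w$ of the speed then obeys, at leading order, the delay equation
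$$
T\big(\dot w(t)+\dot w(t-T)\big)+2\big(w(t)-w(t-T)\big)=0,
$$
whose characteristic equation is $d(\lambda T/2)=0$. The logarithm comes from the pressure, which keeps acting on a column while it climbs the front of the wave.
\end{remark}

\begin{remark}
The energy of the solitary wave is
$$
E(c)=\frac12\int_\R\Big(\zeta_c^2+(1+\zeta_c)u_c^2+\frac13(1+\zeta_c)^3(\partial_zu_c)^2\Big)=c^2\int_\R\frac{\zeta_c^2}{1+\zeta_c},
$$
and it is strictly increasing in $c$. The instability is thus not attached to a turning point. For large $c$, $E'(c)$ is a constant multiple of $c^3(4-\delta\ell+O(\delta))$. This agrees with the value $4-\delta\ell+O(\delta)$ given by Proposition \ref{expansion} for the coefficient of $a^2$ in $D_\delta$, as one expects from \cite{PW}, and provides a check on the logarithmic term.
\end{remark}

\begin{remark}
We do not determine the smallest unstable speed, and the theorem says nothing about moderate speeds. The term $\delta\ell$ in Proposition \ref{eigen} has to overcome a term of order $\delta$. A formal evaluation of the latter, which is neither proved nor used here, suggests that $\re\lambda_1$ becomes positive for $c$ of the order of $10^3$. This would explain why the instability was not seen in \cite{DK}. Such waves lie far outside the range in which (\ref{GN}) approximates the Euler equations, so the theorem is a statement about the model itself.
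\end{remark}

\begin{proof}
Part (i) follows from Proposition \ref{eigen} and Lemma \ref{crest}, since
$$
\gamma=\frac{\sqrt3}{2c}\big(1+O(c^{-2})\big),\qquad\delta\ell=\frac{2\log c}{c^2}+O(c^{-2}).
$$
We fix $c\ge c_1$ and prove (ii). By Lemma \ref{crest}, $\lambda_1(c)$ is an eigenvalue of $A$. Let $\lambda_*$ and $\omega$ be given by Proposition \ref{growth}, and let $R_*$ be an eigenvector for $\lambda_*$ with $\re R_*\ne0$.

\textbf{Step 1}. We construct a solution of (\ref{lag}) by the classical argument for strong unstable manifolds. Writing $V(t,m)=(\ul V+R(t))(m-ct)$, the equation $\partial_tV=F(V)$ becomes
$$
\partial_tR=AR+\mathcal N(R),\qquad\mathcal N(R)=F(\ul V+R)-F(\ul V)-F'(\ul V)R .
$$
By Lemma \ref{ode}, for $R_1,R_2$ small in $X^k$,
$$
|\mathcal N(R_1)-\mathcal N(R_2)|_{X^k}\lesssim\big(|R_1|_{X^k}+|R_2|_{X^k}\big)|R_1-R_2|_{X^k}.
$$
Consider the integral equation
\begin{equation}\label{fix}
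R(t)=\re\big(e^{\lambda_*t}R_*\big)+\int_{-\infty}^te^{(t-t')A}\mathcal N(R(t'))\,dt' .
\end{equation}
Since $2\omega>3\omega/2$, the integral is $O(e^{2\omega t})$ in $X^k$ whenever $R(t)=O(e^{\omega t})$. More precisely, on any fixed ball for the norm $\sup_{t\le-T}e^{-\omega t}|R(t)|_{X^k}$, and for $T$ large, it defines a map with Lipschitz constant $O(e^{-\omega T})$. For each $k\ge2$, there is thus a $T_k$ such that (\ref{fix}) has a solution on $(-\infty,-T_k]$ which is $O(e^{\omega t})$ in $X^k$. The same estimate shows that two such solutions coincide, so that $R$ does not depend on $k$. Multiplying $R_*$ by a small constant, we may take $T_2=0$ and $\inf v\ge\frac12\inf\ul v$ for $t\le0$. The function $R$ is not identically zero, because $e^{-\omega t}\re(e^{\lambda_*t}R_*)$ is a nonzero periodic function of $t$.

The regularity propagates from $t=-T_k$ to $t=0$ by the argument of Ebin and Marsden \cite{EM}. The flow of $F$ in $X^2$ is smooth and commutes with translations, and an element of $X^2$ belongs to $X^k$ if and only if its translates form a $C^{k-2}$ curve in $X^2$. Hence $|R(t)|_{X^k}\le C_ke^{\omega t}$ for all $t\le0$ and all $k$.

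\textbf{Step 2}. We go back to the Eulerian variables. Let
$$
\Phi(t,m)=\ul\Phi(t,m)+\int_{-\infty}^t\big(u(t',m)-\ul u(m-ct')\big)\,dt' .
$$
Then $\partial_t\Phi=u$, and $\partial_m\Phi=v$ because $v_t=u_m$. So $\Phi(t,\cdot)$ is a diffeomorphism of $\R$, and the formula $U(t,\Phi(t,m))=(1/v-1,u)(t,m)$ defines a smooth solution of (\ref{GN}) with depth bounded from below. Set $\Theta_t=\Phi(t,\cdot)\circ\ul\Phi(t,\cdot)^{-1}$. In every Sobolev norm, we have
$$
\Theta_t-\mathrm{Id}=O(e^{\omega t}),\qquad U(t)\circ\Theta_t-U_c(\cdot-ct)=O(e^{\omega t}).
$$
Since $U_c$ belongs to all the Sobolev spaces, (\ref{conv}) follows from the standard estimates for the composition and inversion of diffeomorphisms (see \cite{IKT}).

\textbf{Step 3}. We prove (\ref{dist}). Assume on the contrary that $U_{c^n}(\cdot-x^n)\to U(0)$ in $L^2$ for some sequences $c^n>1$ and $x^n\in\R$. The speeds $c^n$ are bounded, since $|\zeta_{c'}|_2\to\infty$ as $c'\to\infty$. If $c^n\to1$ or $|x^n|\to\infty$ along a subsequence, then $U(0)=0$. Otherwise $U(0)$ is a translate of some $U_{c'}$. Solutions of (\ref{GN}) with positive depth are unique in $X^2$ \cite[Theorem 1]{Israwi}, and the equations are reversible in time. Therefore $U$ is zero or a solitary wave for all $t\le0$, and (\ref{conv}) forces $U(t)=U_c(\cdot-ct)$.

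In that case $\Phi$ and $\ul\Phi$ are two mass parametrizations of the same solution, so that $\Phi(t,m)=\ul\Phi(t,m+m_0)$ for some constant $m_0$. As $\Phi-\ul\Phi$ belongs to $L^2$ and tends to $m_0$ at infinity, $m_0=0$. This gives $R\equiv0$, a contradiction.

Finally, by (\ref{conv}), the initial conditions $U(-T,\cdot-cT)$ converge to $U_c$ in every $X^s$ as $T\to\infty$. The corresponding solutions are smooth on $[0,T]$ and are translates of $U(0)$ at time $T$. This proves the last assertion.
\end{proof}

\appendix

\section{Existence of the solution decaying ahead of the wave}\label{appA}
We prove Lemma \ref{front}. The unknowns are $g=n'$ and $\varphi$, with $n(r)=\int_0^rg$, and we solve
\begin{equation}\label{fp}
\left\{
\begin{array}{l}
\dsp g=\frac1{\rho^2}\Big(\int_0^rf[\varphi]-2a\rho n-\int_0^r(a^2+2\beta\rho)n\Big),\vspace{2mm}\\
\dsp\varphi=1-\int_r^1\frac{2\delta n}{G^2}.
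\end{array}
\right.
\end{equation}
We work with continuous functions on $(0,1]$ and the norms
$$
\|g\|_{\rm I}=\sup_{(0,1]}e^{-\Gamma r}\rho^{1/2}K^{-1}|g|,\qquad\|\varphi\|_{\rm II}=\sup_{(0,1]}\rho^{1/2}|\varphi|,
$$
where $\Gamma\ge1$ will be chosen later. Until then, the constants depend only on $a_0$.

The functions $K$ and $\rho$ are increasing on $[0,1]$. Moreover $\rho$ is concave and vanishes at $0$, so that $\rho(r_1)\ge\rho(r)r_1/r$ for $r_1\le r$. For every $\Gamma\ge0$, it follows that
\begin{equation}\label{weight}
\int_0^r\frac{e^{\Gamma r_1}}{\rho(r_1)^{1/2}}\,dr_1\le\frac{e^{\Gamma r}}{\rho(r)^{1/2}}\int_0^r\Big(\frac r{r_1}\Big)^{1/2}e^{-\Gamma(r-r_1)}dr_1\lesssim\frac{e^{\Gamma r}}{\rho(r)^{1/2}}\min\Big(r,\frac1\Gamma\Big),
\end{equation}
as one sees by splitting the integral at $r/2$. Since $r\le\rho K$ and $1/\rho\le1+\delta/r$, we have
$$
\min\Big(r,\frac1\Gamma\Big)\le\rho\,\min(K,q),\qquad q:=\frac1\Gamma+\delta .
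$$
We deduce that
\begin{equation}\label{estn}
|n|\lesssim\min(K,q)\,K\rho^{1/2}e^{\Gamma r}\|g\|_{\rm I}.
\end{equation}
$\bullet$ Estimate of the source term. By (\ref{weight}) with $\Gamma=0$, $|Z|\lesssim r\rho^{-1/2}\|\varphi\|_{\rm II}$. Since $1-\delta^2/K^2\le2\rho$ and $\beta r\le2\rho$, the definition (\ref{deff}) gives
\begin{equation}\label{estf}
|f[\varphi]|\lesssim\rho^{1/2}\|\varphi\|_{\rm II},\qquad\int_0^r|f[\varphi]|\lesssim K\rho^{3/2}\|\varphi\|_{\rm II}.
\end{equation}
$\bullet$ Estimate of the terms containing $n$. We use (\ref{estn}) with the factor $q$, together with $r\le\rho K$, $K\le3$ and $\beta K\le2$. This yields
$$
\rho|n|+\int_0^r(1+\beta\rho)|n|\lesssim q\,K\rho^{3/2}e^{\Gamma r}\|g\|_{\rm I}.
$$
$\bullet$ Estimate of the second equation. We use (\ref{estn}) with the factor $K$, which gives $|n|/G^2\lesssim e^\Gamma\rho^{-3/2}\|g\|_{\rm I}$. Since $\rho\le2r/\delta$, we also have
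$$
\int_r^1\rho^{-3/2}\lesssim\int_r^1\Big(1+\Big(\frac\delta{r_1}\Big)^{3/2}\Big)dr_1\lesssim1+\delta\Big(\frac\delta r\Big)^{1/2}\lesssim\rho(r)^{-1/2}.
$$

Let $(\tilde g,\tilde\varphi)$ be the right-hand side of (\ref{fp}). The three estimates above show that, for some $C\ge1$ depending only on $a_0$,
$$
\|\tilde g\|_{\rm I}\le Cq\|g\|_{\rm I}+C\|\varphi\|_{\rm II},\qquad\|\tilde\varphi-1\|_{\rm II}\le C\delta e^\Gamma\|g\|_{\rm I}.
$$
We fix $\Gamma=8C$, and take $\delta$ so small that $C\delta\le1/8$ and $2C^2\delta e^\Gamma\le1/4$. The linear part of the affine map $(g,\varphi)\mapsto(\tilde g,\tilde\varphi)$ then has norm at most $1/2$ for $\|g\|_{\rm I}+2C\|\varphi\|_{\rm II}$. Hence (\ref{fp}) has a unique solution, with $\|g\|_{\rm I}\lesssim1$ and $\|\varphi-1\|_{\rm II}\lesssim\delta$. With (\ref{estn}), this gives (\ref{bounds}).

The solution is smooth on $(0,1]$, and it solves (\ref{red}), as one sees by differentiating (\ref{fp}). It is the sum of a uniformly convergent Neumann series whose terms are polynomials in $a$, and is therefore holomorphic in $a$. \qed

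\section{Growth of the linearized flow}\label{appB}
We prove Proposition \ref{growth}. Fix an integer $k\ge1$. The operator $A$ is a bounded perturbation of $c\partial_\xi$, so it generates a group on $X^k$. The main point is that $e^{A}$ is similar to the sum of a contraction and a compact operator.

We write $B_1\equiv B_2$ when $B_1-B_2$ is compact, and use two standard facts.\\
(a) Multiplication by a Schwartz function is compact from $H^{s+1}$ to $H^s$.\\
(b) If $\alpha$ is bounded and $\partial_\xi\alpha$ is a Schwartz function, its commutator with a classical Fourier multiplier of order $l$ is compact from $H^s$ to $H^{s-l}$.

Linearizing (\ref{ell}), we find $F'(\ul V)(R_1,R_2)=(\partial_\xi R_2,-\partial_\xi\pi)$, where
$$
(-\partial_\xi^2+3\ul v^4)\pi=(\alpha_1-3)R_1+\alpha_2\partial_\xi R_2,
$$
$$
\alpha_1=3+3\ul v-12\ul v^3\ul p-\frac{2\ul u_\xi^2}{\ul v^2},\qquad\alpha_2=\frac{4\ul u_\xi}{\ul v}.
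$$
The functions $\alpha_1$, $\alpha_2$ and $\ul v-1$ decay exponentially with all their derivatives. By (a) and the resolvent identity, $(-\partial_\xi^2+3\ul v^4)^{-1}\equiv\frac13\Lambda^{-2}$ as operators from $H^k$ to $H^{k+2}$.

We take $Q=(\Lambda^kR_1,\Lambda^{k+1}R_2)\in L^2\times L^2$ as a new unknown. Let $S=\partial_\xi\Lambda^{-1}$, which is bounded and skew-adjoint. By (b), the operator $A$ becomes $c\partial_\xi+\mathcal J+\mathcal B$ up to a compact operator, with
$$
\mathcal JQ=(SQ_2,SQ_1),\qquad\mathcal BQ=\Big(0,-\frac13\big(\alpha_1SQ_1+\alpha_2S^2Q_2\big)\Big).
$$
Let $\chi=\sech(\nu\xi)$, with $\nu>0$ so small that $\alpha_1/\chi^2$ and $\alpha_2/\chi^2$ are bounded. Let $\mathcal B_0$ be the operator obtained from $\mathcal B$ by replacing $\alpha_i$ with $\alpha_i/\chi^2$. Then $\mathcal B\equiv\chi\mathcal B_0\chi$ by (b). Now let $\psi$ be a primitive of $\|\mathcal B_0\|\chi^2/c$; it is a bounded function. Using (b) once more, we get
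$$
e^{\psi}\big(c\partial_\xi+\mathcal J+\mathcal B\big)e^{-\psi}\equiv A_0:=c\partial_\xi+\mathcal J+\chi\big(\mathcal B_0-\|\mathcal B_0\|\big)\chi .
$$
The operator $c\partial_\xi+\mathcal J$ is skew-adjoint, and the last term is bounded and dissipative. Hence $\|e^{tA_0}\|\le1$ for $t\ge0$. A compact perturbation of a generator changes the semigroup by compact operators \cite{EN}. The essential spectral radius of $e^A$ is therefore at most $1$, and its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Let $e^\omega$ be the spectral radius of $e^A$ on $X^k$. Every eigenvalue of $A$ has real part at most $\omega$, so that $\omega>0$ by assumption. Thus $e^A$ has an eigenvalue of modulus $e^\omega$. Its eigenspace is finite dimensional and invariant under the group, so it contains an eigenvector of $A$, for an eigenvalue $\lambda_*$ with $\re\lambda_*=\omega$. The spectral radius formula gives $\|e^{tA}\|_{X^k\to X^k}\le C_ke^{3\omega t/2}$ for $t\ge0$.

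It remains to see that $\omega$ does not depend on $k$. If $R\in X^k$ and $AR=\lambda R$, then $c\partial_\xi R=\lambda R-F'(\ul V)R$ belongs to $X^k$, and so $R\in X^{k+1}$. By induction, the eigenvectors belong to all the spaces $X^k$. The eigenvalues of $A$, and their maximal real part $\omega$, are thus the same in each of these spaces. \qed

\end{document}
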